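\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\p}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\pl}{{\mathfrak p}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\nrd}{\operatorname{Nrd}}
\newcommand{\trd}{\operatorname{Trd}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Undecidability of $R$-equivalence over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

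\section{Introduction}

Let $K$ be a $p$-adic field and $X$ a smooth, projective, rationally
connected variety over $K$. Two points $P,P'\in X(K)$ are
{\it $R$-equivalent} if they are joined by a {\it chain}, that is, by
$K$-morphisms $\phi_1,\dots,\phi_m:\p^1\to X$ with $\phi_1(0)=P$,
$\phi_j(\infty)=\phi_{j+1}(0)$ and $\phi_m(\infty)=P'$. The set $X(K)/R$
of equivalence classes is finite by a theorem of Koll\'ar
\cite[1.5]{kol99}. We prove that this finite set cannot be computed.
This holds already for geometrically rational varieties with
universally trivial Chow group of zero cycles (\ref{main.thm}), and
also for smooth Fano hypersurfaces (\ref{hyp.thm}).

The problem of determining $X(K)/R$ goes back to Manin \cite{manin}.
There is a cohomological formula for compactifications of tori
\cite{cts}. There is only one class for most cubic surfaces with good
reduction \cite{sd}, and for varieties with smooth, separably
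rationally connected reduction over a large enough residue field
\cite{ksz}. Individual cases can be hard; a $2$-adic cubic surface
considered in \cite{manin} was settled only recently \cite{ksh}.

Still, there were reasons to expect an algorithm. Over $\R$ the classes
are the connected components of $X(\R)$ \cite[1.7]{kol99}, and these can
be computed. The first order theory of $K$ is decidable \cite{ak, pr}, so
for every $e$ one can test whether two points are joined by a chain of
total degree at most $e$. For each $X$ some value of $e$ suffices for all
pairs of equivalent points. The only missing piece is an effective
bound for $e$, and it turns out that there is none.

In order to speak about algorithms, we fix a global field $K_0$ which is
dense in $K$ and use varieties and points defined over $K_0$. For
$K=\Q_p$ one can take $K_0=\Q$. We also fix a recursively enumerable set
$S$ of positive integers.

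\begin{thm}\label{main.thm}
Let $K$ be a finite extension of $\Q_p$. There is an algorithm which,
given a positive integer $i$, produces a smooth, projective variety $X_i$
over $K_0$ and points $P_i,P'_i\in X_i(K_0)$ such that
$$
P_i \mbox{ and } P'_i \mbox{ are $R$-equivalent over } K
\quad\Longleftrightarrow\quad i\in S.
$$
The $X_i$ have the following further properties.
\begin{enumerate}
\item The dimension of $X_i$ does not depend on $i$.
\item $X_i$ becomes rational over each of three extensions of $K_0$, of
degrees $6$, $10$ and $15$.
\item $\deg: CH_0((X_i)_L)\to \Z$ is an isomorphism for every field
$L\supset K_0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{hyp.thm}
Let $K$ be a nonarchimedean local field of any characteristic. There is
an algorithm which, given a positive integer $i$, produces a smooth Fano
hypersurface $X_i$ in a projective space over $K_0$ and points
$P_i,P'_i\in X_i(K_0)$ which are $R$-equivalent over $K$ iff $i\in S$.
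\end{thm}

\begin{cor}\label{main.cor}
Let $K$ be a finite extension of $\Q_p$. Let $X$ run through the smooth,
projective, geometrically rational varieties over $K_0$, or through the
smooth Fano hypersurfaces over $K_0$. In either case, no algorithm can
\begin{enumerate}
\item decide whether two points of $X(K_0)$ are $R$-equivalent over $K$,
\item find an $e$ such that any two $R$-equivalent points of $X(K)$ are
joined by a chain of total degree at most $e$, or
\item compute the number of elements of $X(K)/R$.
\end{enumerate}
\end{cor}

Proof. For (1) choose $S$ to be nonrecursive. The existence of a chain of
total degree at most $e$ between two points is a first order condition.
The theory of $K$ with constants from $K_0$ is decidable \cite{ak, pr},
so an algorithm for (2) would give one for (1).

By \cite[1.4 and 4.2]{kol99}, every point of $X(K)$ is joined to all
nearby points by chains of bounded degree. Let $\nu=|X(K)/R|$. Since
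$X(K)$ is compact, the following holds for some $e$: there are $\nu$
points of $X(K)$ such that every point of $X(K)$ is joined to one of them
by a chain of total degree at most $e$. If $\nu$ is known, such an $e$ can
be found by testing $e=1,2,\dots$. The $\nu$ points meet every class, so
they lie in different classes. Hence $2e$ is a bound as in (2). Thus an
algorithm for (3) would give one for (2).\qed

\begin{rem}
By (\ref{main.thm}.3), rational equivalence and Brauer equivalence are
trivial on $X_i(K)$, so the classes in question are invisible to both.
Complex rationally connected varieties which are universally
$CH_0$-trivial, but not $R$-trivial over some extension field, were
recently constructed in \cite{fl} by other methods.

Our varieties have large dimension, and the results say nothing about
surfaces. The chains that we construct are defined over $K$, and we make
no claim about deciding $R$-equivalence over $K_0$.
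\end{rem}

The proof has two parts. Let $k$ be the residue field of $K$. In
Section 2 we encode the condition $i\in S$ in a projective scheme $Z_i$
over $k(x)$. This follows the plan of Pheidas's solution of Hilbert's
tenth problem for $k(x)$ \cite{ph87, ph91}, combined with ideas of Pasten
\cite{pasten} and Poonen \cite{poonen}. In Sections 3 and 4 we use norm
forms to force every chain from $P_i$ to $P'_i$ to have a reduction which
is a point of $Z_i$. Anisotropic forms were used to restrict rational
curves in \cite[Sec.\ 5]{kol04}, where quartics over $\Q(t)$ with
infinitely many $R$-equivalence classes are constructed.

The difficulty in joining the two parts is that a chain has no preferred
parameter. It gives a point of $Z_i$ only over some unknown extension
$k(w)\supset k(x)$. (For affine schemes, questions of this kind are
studied in \cite{tyrrell, exdef}.) We deal with this by the substitution
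$x=y^{2p}/\pi$, where $\pi$ is a uniformizer. It forces the extension to
have odd degree and to be unramified over $x=1$ (\ref{cross.lem}), and
$Z_i$ is built so that such extensions do no harm.

\section{Projective schemes over rational function fields}

In this section $k=\F_q$ is a finite field of characteristic $p$. An
{\it additive system} is a finite list of relations between unknowns
$a,b,c,\dots$, each of one of the types
$$
a=m \mbox{ (a given positive integer)},\qquad a+b=c,\qquad a\sim b,
$$
where $a\sim b$ means that $a/b\in q^{\Z}$. Solutions are taken in
positive integers.

\begin{lem}(cf.\ \cite{ph87})\label{add.lem}
There is an additive system $\Sigma$ with a distinguished unknown $a_0$
such that $\Sigma$ has a solution with $a_0=i$ iff $i\in S$.
\end{lem}

Proof. By \cite{mat}, $S$ is a projection of the set of positive integer
solutions of a polynomial equation. After naming the intermediate
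results, this equation becomes a system of relations $a=m$, $a+b=c$ and
$ab=c$. So it is enough to express $ab=c$ by an additive system with
auxiliary unknowns.

We can express $a<b$, and $Q$ is a power of $q$ iff $Q\sim 1$. For such a
$Q$ we claim that
$$
b=Qa \quad\Longleftrightarrow\quad b+Q\sim a+1 \qtq{and} b+2Q\sim a+2.
$$
The implication from left to right is clear. Conversely, set
$\rho_j=(b+jQ)/(a+j)$. Then $\rho_2/\rho_1$ lies strictly between $1/2$
and $2$ and belongs to $q^{\Z}$, so $\rho_1=\rho_2$. Subtracting the
equations $b+jQ=\rho_1(a+j)$ gives $\rho_1=Q$, and then $b=Qa$.

Thus we can multiply by powers of $q$. Now $ab=c$ holds iff there are
powers $T,Q,R$ of $q$ and positive integers $A,B,g,h$ such that
$$
\begin{array}{c}
Q=T\cdot T,\qquad a<T,\qquad b<T,\qquad c+1<Q,\\[2pt]
(Q-1)A=R-1,\qquad (Q-1)B=(R-1)b,\\[2pt]
A=a+(Q-1)g,\qquad B=c+(Q-1)h.
\end{array}
$$
Indeed, these imply that $B=Ab$, so $c\equiv ab \bmod (Q-1)$, and both $c$
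and $ab$ are less than $Q-1$. Conversely, if $ab=c$, take $T$ large and
$R=Q^{a+Q-1}$. Then $A=(R-1)/(Q-1)$ is larger than $a$ and congruent to
$a$ modulo $Q-1$, and we can take $B=Ab$.\qed
\medskip

The unknown $a$ will be represented by a function which vanishes to order
$a$ at a suitable place. The relation $\sim$ then comes from the Frobenius
map. We need the following variant of a result of Pasten, valid also for
$p=2$.

\begin{lem}(cf.\ \cite{pasten})\label{frob.lem}
Assume that $q\geq 9$. Let $f,h\in k(w)$ with $h$ nonconstant. The
following are equivalent.
\begin{enumerate}
\item For every $c\in k$ there is a point $(s:t)\in \p^1(k(w))$ such that
$(f-c)s^{q-1}=(h-c)t^{q-1}$.
\item $f=h^{q^j}$ or $h=f^{q^j}$ for some $j\geq 0$.
\end{enumerate}
\end{lem}

Proof. If $f=h^{q^j}$ then $(f-c)/(h-c)=(h-c)^{q^j-1}$ is a $(q-1)$st
power. Together with the symmetric case, this shows that (2) implies (1).

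Assume (1). Let $g\in k(w)$ be a separable function of degree $\delta$.
Call a point of $\p^1(\bar k)$ {\it good} for $g$ if $g$ is unramified
there and takes a value in $k$. By the Hurwitz formula, the ramification
indices of $g$ which are larger than 1 add up to at most $4\delta-4$.
Hence there are more than $(q-4)\delta$ good points.

Write $h=h_0^{p^b}$ with $h_0$ separable. If $f$ is constant, pick a good
point for $h_0$ where $h$ has a value $c\neq f$. There $h-c$ has order
$p^b$, which is not divisible by $q-1$. This contradicts (1).

So $f=f_0^{p^a}$ with $f_0$ separable. By symmetry we may assume that
$\delta:=\deg f_0\geq \deg h_0$. Let $P$ be good for $f_0$ and set
$c=f(P)$. Then $\ord_P(f-c)=p^a$, so $\ord_P(h-c)\neq 0$ by (1). Thus
either $h(P)=c$, or $P$ is one of the at most $\delta$ poles of $h$. We
obtain more than $(q-5)\delta$ points where $f$ and $h$ have the same
value, and this value is in $k$.

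Write $q=p^r$ and choose integers $0\leq a',b'\leq r/2$, one of them zero,
such that $a'-b'\equiv a-b \bmod r$. The function
$f_0^{p^{a'}}-h_0^{p^{b'}}$ vanishes at all the above points and has
degree at most $(\sqrt q+1)\delta\leq (q-5)\delta$. Hence it is zero.
Therefore $f^{p^{a'+b}}=h^{p^{a+b'}}$, which gives (2) since
$a'+b\equiv a+b' \bmod r$.\qed

\begin{defn}\label{adm.defn}
A function $\xi\in k(w)$ is {\it admissible} if its degree is odd and
all zeros of $\xi-1$ on $\p^1$ are simple. In this case we also call the
extension $k(x)\subset k(w)$ given by $x\mapsto \xi$ admissible.

Admissibility is preserved by finite extensions of $k$. If $\xi$ is
admissible, then the degrees of the zeros of $\xi-1$ add up to an odd
number. So $k(w)$ has a place $\pl$ of odd degree such that
$\ord_{\pl}(\xi-1)=1$.
\end{defn}

\begin{prop}\label{code.prop}
There are an integer $n$ and an algorithm which, given $i$, produces a
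closed subscheme $Z_i\subset (\p^1)^n$ over $k(x)$ with the following
properties.
\begin{enumerate}
\item If $i\in S$ then $Z_i$ has a $k(x)$-point.
\item If $Z_i$ has a point over an admissible extension
$k(w)\supset k(x)$ then $i\in S$.
\end{enumerate}
\end{prop}

Proof. We first assume that $q\geq 9$, and construct $Z_i$ in a product
of projective spaces which does not depend on $i$. Set $\tau=x-1$.
Whenever an admissible extension is given, $\pl$ denotes a place as in
(\ref{adm.defn}), so that $\ord_{\pl}\tau=1$.

As in \cite{poonen}, integrality is expressed by traces of quaternions of
norm 1. Let $A$ be the cyclic quaternion algebra
$\bigl(\F_{q^2}(x)/k(x),\ \tau/(\tau-1)\bigr)$. It is ramified exactly at
$\tau=0$ and $\tau=1$. Since $\pl$ has odd degree and $\tau/(\tau-1)$ is a
uniformizer at $\pl$, the algebra $A$ stays a division algebra over the
completion of $k(w)$ at $\pl$. Choose $c_0\in k$ such that $T^2-c_0T+1$ is
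irreducible over $k$. This is possible since $\F_{q^2}$ has $q+1$ elements
of norm 1, and at most 2 of them are in $k$.

We say that a point $z=t/s$ of $\p^1$ is {\it bounded} if there is a point
$(\alpha:\eta)\in \p(A\oplus k(x))\cong \p^4$, defined over the same field,
such that
$$
\nrd \alpha=\eta^2 \qtq{and}
s^2\trd\alpha=\bigl(c_0s^2+\tau(\tau-1)t^2\bigr)\eta.
$$
This notion has the following two properties.
\begin{enumerate}\setcounter{enumi}{2}
\item Every $z\in k[\tau]$ is bounded over $k(x)$.
\item If $z$ is bounded over an admissible extension, then
$z\neq\infty$ and $\ord_{\pl}z\geq 0$.
\end{enumerate}

To see (3), set $\sigma=c_0+\tau(\tau-1)z^2$. The polynomial
$T^2-\sigma T+1$ reduces to $T^2-c_0T+1$ at $\tau=0$ and at $\tau=1$. So it
defines a quadratic field extension in which both ramified places of $A$
are inert. By the Albert--Brauer--Hasse--Noether theorem this field splits
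$A$, hence it embeds into $A$. Let $\alpha$ be the image of $T$ and
$\eta=1$.

To see (4), note that $\eta\neq 0$ since $\nrd$ is anisotropic over
$k(w)$. The second equation then shows that $s\neq 0$. An element of
norm 1 in a division algebra over a local field has integral trace.
Applying this to $\alpha/\eta$ gives $1+2\ord_{\pl}z\geq 0$.

Write $f\approx h$ for the condition (\ref{frob.lem}.1). Let $\Sigma_i$
be the system of (\ref{add.lem}) together with the relation $a_0=i$. For
every unknown $a$ introduce four points $z_a,z'_a,z''_a,z'''_a$ of $\p^1$.
We require that they are all bounded and that
$$
z_a=\tau z'_a,\qquad z_az''_a=z'''_a,\qquad z'''_a\approx \tau.
$$
For the relations $a=m$, $a+b=c$ and $a\sim b$ of $\Sigma_i$ we require,
respectively, that
$$
z_a=\tau^m,\qquad z_az_b=z_c,\qquad z_a\approx z_b.
$$
Add a factor $\p^4$ for each boundedness condition and $q$ factors $\p^1$
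for each condition $\approx$, and homogenize all equations. This defines
$Z_i$. By (4), the homogenization does not introduce points with an
infinite $z$-coordinate over any admissible extension.

A solution of $\Sigma_i$ gives a $k(x)$-point of $Z_i$. Take $z_a=\tau^a$
and $z'''_a=\tau^{q^j}$ with $q^j\geq a$, and use (3) and
(\ref{frob.lem}). Conversely, consider a point of $Z_i$ over an admissible
extension. By (\ref{frob.lem}), $z'''_a$ is nonconstant, so $z_a\neq 0$.
By (4), $\ord_{\pl}z_a$ is a positive integer. In particular $z_a$ is
nonconstant, and (\ref{frob.lem}) applies to the conditions
$z_a\approx z_b$. Hence $a\mapsto \ord_{\pl}z_a$ is a solution of
$\Sigma_i$. This proves (1) and (2) for $Z_i$.

If $q<9$, we carry out the construction over $k'=\F_{q^4}$ and take the
Weil restriction from $k'(x)$ to $k(x)$. Its points over $k(w)$ are the
points of the original scheme over $k'(w)$, so (1) and (2) still hold.

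In all cases $Z_i$ lies in a projective variety independent of $i$, hence
in a fixed $\p^m$ with coordinates $T_0,\dots,T_m$. Set
$n=\binom{m+1}{2}$ and define $Z'_i\subset Z_i\times (\p^1)^n$ by the
equations $T_at_{ab}=T_bs_{ab}$ for $a<b$. Every point of $Z_i$ over a
field lifts to a point of $Z'_i$ over the same field. For given points
$(s_{ab}:t_{ab})$ the equations are linear in $T$, and any two solutions
are proportional since all their $2\times 2$ minors vanish. Thus the
proper morphism $Z'_i\to (\p^1)^n$ is a closed embedding. We replace $Z_i$
by its image, whose equations are found by elimination.\qed

\section{Gauss valuations and chains of rational curves}

From now on $K$ is a nonarchimedean local field with valuation ring $O$
and residue field $k=\F_q$ of characteristic $p$. Set $O_0=O\cap K_0$ and
fix a uniformizer $\pi\in O_0$. The valuation $v$ and its extensions are
normalized by $v(\pi)=1$. We put $v(0)=\infty$ and $v(\infty)=-\infty$.

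\begin{say}[Gauss valuations]\label{gauss.say}
For $r\in \R$ let $v_r$ be the valuation of $K(u)$ given by
$v_r(\sum a_ju^j)=\min_j\,(v(a_j)+jr)$, and let $F_r$ be the completion.
The following properties are checked directly on polynomials. Here
$g\in K(u)^*$.
\begin{enumerate}
\item The function $r\mapsto v_r(g)$ is continuous and consists of
finitely many linear pieces $a+br$ with $a,b\in\Z$. It tends to $v(g(0))$
as $r\to\infty$ and to $v(g(\infty))$ as $r\to-\infty$.
\item If $r$ is irrational, then the value group is $\Z\oplus\Z r$ and the
residue field is $k$.
\item If $r=l/m$ in lowest terms with $m>0$, then the residue field is
$k(w)$, where $w$ is the residue of $u^m/\pi^l$. If $v_r(g)=0$ and $\bar g$
is the residue of $g$, then for small $\epsilon>0$
$$
v_{r+\epsilon}(g)=m\epsilon\ord_0\bar g\qtq{and}
v_{r-\epsilon}(g)=m\epsilon\ord_{\infty}\bar g.
$$
\end{enumerate}
\end{say}

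The next lemma is the source of admissible extensions. It holds with no
restriction on the degree of $\psi$.

\begin{lem}\label{cross.lem}
Let $\psi\in K(u)$ satisfy $v(\psi(0))\geq 1$ and $v(\psi(\infty))\leq 0$.
Then there is an $r\in\Q$ such that $v_r(\psi^{2p}/\pi)=0$ and the residue
$\xi\in k(w)$ of $\psi^{2p}/\pi$ is admissible.
\end{lem}

Proof. By (\ref{gauss.say}.1), the function $r\mapsto v_r(\psi)$ is less
than $1/(2p)$ for $r\ll 0$ and greater than $1/(2p)$ for $r\gg 0$. Since
$1/(2p)\notin\Z$, this value is taken only at finitely many points, and
these are rational. Choose such a point $r=l/m$ where the function passes
from below $1/(2p)$ to above it. By (\ref{gauss.say}.3), $\xi$ has a zero
at $w=0$ and a pole at $w=\infty$.

Write $\psi=\pi^au^bg$ with $a,b\in\Z$ and $v_r(g)=0$. The monomial
$\pi^{2pa-1}u^{2pb}$ has valuation $0$, so it equals $(u^m/\pi^l)^j$ for
some $j\in\Z$. Comparing the exponents of $\pi$ gives $2pa-1=-jl$. Hence
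$$
\xi=w^j\bar g^{2p}\qtq{with $j$ prime to $2p$.}
$$
The zero of $\xi$ at $w=0$ has odd order and its other zeros have even
order, so $\deg\xi$ is odd. Furthermore $d\xi=j\xi\, dw/w$. A zero of
$\xi-1$ is different from $0$ and $\infty$, so $d\xi$ does not vanish
there and the zero is simple.\qed

\begin{say}[Norm forms]\label{norm.say}
For every $m\geq 2$ choose a monic polynomial of degree $m$ over $O_0$
which is irreducible modulo $\pi$, and let $\omega_m$ be a root of it.
Then $K_m=K(\omega_m)$ is the unramified extension of degree $m$. Let
$N_m(a_1,\dots,a_m)$ be the norm of $\sum a_j\omega_m^{j-1}$ and set
$B_m(s,t)=N_m(s,t,0,\dots,0)$. These forms have coefficients in $O_0$. The
reduction of $B_m$ is irreducible, and the reduction of $N_m$ has no
nontrivial zero over $k$. Therefore
$$
v\bigl(N_m(a_1,\dots,a_m)\bigr)=m\cdot\min_j v(a_j)
$$
holds over $K$, and over $F_r$ for every irrational $r$.
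\end{say}

\begin{say}[The basic equation]\label{basic.say}
Fix $i$ and let $Z_i\subset(\p^1)^n$ be as in (\ref{code.prop}). Set
$\PP=(\p^1)^{n+1}$, with coordinates $(s_j:t_j)$ for $0\leq j\leq n$. We
write $x=t_0/s_0$ and $z=(t_1/s_1,\dots,t_n/s_n)$.

Clear the denominators in the equations of $Z_i$, and replace each
equation by its products with all monomials of a suitable multidegree.
Allowing repetitions, $Z_i$ is then defined by forms
$\bar e_1,\dots,\bar e_D$ over $k$ of multidegree $(d-2,d,\dots,d)$, where
$6\mid d$ and $30\mid D$. Lift them to forms $e_\nu$ over $O_0$ and set
$$
g_\nu=t_0(s_0-\pi t_0)\,e_\nu,\qquad
h=\prod_{j=0}^n B_D(s_j,t_j)^{d/6},
$$
$$
f=\pi^3N_D(g_1,\dots,g_D)+\pi^6h^6.
$$
The form $f$ has multidegree $(dD,\dots,dD)$. We denote by $f(x,z)$ and
$h(x,z)$ the polynomials obtained by setting all $s_j=1$.

Take a second copy of $\PP$ with affine coordinates $(y,z)$, and let
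$\theta:\PP\to\PP$ be the $K_0$-morphism
$(y,z)\mapsto (y^{2p}/\pi,z)$. Let $W\subset \A^6\times\A^{n+1}$ be given
by
$$
N_6(a)=f(y^{2p}/\pi,z)\neq 0.
$$
The $g_\nu$ vanish for $x=0$ and for $x=1/\pi$, that is, over $y=0$ and
$y=1$. So for these two values of $y$ the right hand side is $(\pi h)^6$.
Since $h$ does not vanish at $K$-points, we have the points
$$
P(y,z)=\bigl((\pi h(y^{2p}/\pi,z),0,\dots,0),\,y,\,z\bigr)\in W(K)
$$
for $y\in\{0,1\}$ and $z\in K^n$. Set $P=P(0,0)$ and $P'=P(1,0)$. Both are
defined over $K_0$.
\end{say}

\begin{lem}\label{exist.lem}
If $i\in S$, then $P$ and $P'$ are joined by a sequence of rational maps
$\A^1_K\map W_K$, each defined at the two end points $0$ and $1$.
\end{lem}

Proof. A $k(x)$-point of $Z_i$ is given by pairs $(\bar s_j,\bar t_j)$ for
$1\leq j\leq n$, each consisting of two coprime binary forms of the same
degree in $s_0,t_0$. Lift them to forms $s_j,t_j$ over $O$, in such a way
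that no $s_j$ vanishes at $x=0$ or at $x=1/\pi$. After substituting these
forms, every $g_\nu$ becomes divisible by $\pi$. Since $D>3$, the form $f$
becomes $\pi^6\Pi$, where $\Pi\in O[s_0,t_0]$ is congruent to $h^6$ modulo
$\pi$.

Every zero of the reduction of $\Pi$ is mapped to a zero of the reduction
of $B_D$, either by the identity or by one of the $k$-morphisms
$(\bar s_j:\bar t_j)$. So the residue field of such a zero contains
$\F_{q^6}$. It follows that the leading coefficient of $\Pi(1,x)$ is a
unit, and that every root of $\Pi(1,x)$ generates an extension of $K$
containing $K_6$. Thus every monic irreducible factor of $\Pi(1,x)$ is a
norm from $K_6[x]$. Units are norms from $K_6$, hence
$\Pi(1,x)=N_6(\Xi(x))$ for some $\Xi\in K[x]^6$. The formulas
$$
x=\frac{y^{2p}}{\pi},\qquad z_j=\frac{t_j(1,x)}{s_j(1,x)},\qquad
a=\pi\,\Xi(x)\prod_{j=1}^n s_j(1,x)^{-dD/6}
$$
give a rational map from the $y$-line to $W$. It is defined at $y=0$ and
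at $y=1$.

It remains to join a point $(a,y,z)\in W(K)$ with $y\in\{0,1\}$ to
$P(y,0)$. View $a$ as an element of $K_6$. Its norm is $c^6$, where
$c=\pi h(y^{2p}/\pi,z)$. By Hilbert's Theorem 90,
$a=c\lambda/\sigma(\lambda)$ where $\lambda\in K_6^*$ and $\sigma$
generates the Galois group of $K_6/K$. Replacing $\lambda$ by
$1+t(\lambda-1)$ joins $(a,y,z)$ to $P(y,z)$. Finally $t\mapsto P(y,tz)$
joins $P(y,z)$ to $P(y,0)$.\qed
\medskip

For the converse we measure how close a point is to the common zeros of
the $g_\nu$. Let $b\in\PP(F_r)$. Choose {\it normalized} coordinates for
it, meaning that $\min(v(s_j),v(t_j))=0$ for every $j$, and set
$\gamma(b)=\min_\nu v(g_\nu(b))$. We say that $b$ is {\it confined} if
$\gamma(\theta(b))\geq 3/D$. The confined points form a closed subset of
$\PP(F_r)$ in the topology given by the valuation.

\begin{lem}\label{value.lem}
Let $r$ be irrational and $\Gamma=\Z\oplus\Z r$. If $b\in\PP(F_r)$ is not
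confined, then $v(f(\theta(b)))\in 3+30\Gamma$ for every choice of
coordinates for $\theta(b)$. For normalized coordinates this value is less
than $6$.
\end{lem}

Proof. In normalized coordinates the two terms of $f$ have valuations
$3+D\gamma(\theta(b))<6$ and $6$, by (\ref{norm.say}). Rescaling the
coordinates changes $v(f)$ by an element of $dD\,\Gamma$.\qed
\medskip

A $K$-morphism $\phi$ from $\p^1$ to a variety is in particular a
$K(u)$-point of it, and so gives an $F_r$-point $\phi_r$ for every $r$.

\begin{lem}\label{conv.lem}
Assume that a chain in $\PP$ joins a $K$-point with $y=0$ to a $K$-point
with $y=1$. Assume also that $\phi_r$ is confined for every member $\phi$
of the chain and every irrational $r$. Then $i\in S$.
\end{lem}

Proof. At every $K$-point either $v(y)\geq 1$ or $v(y)\leq 0$. So the
chain has a member $\phi$ such that $\psi=y\circ\phi$ satisfies the
assumptions of (\ref{cross.lem}). Represent $\theta\circ\phi$ by pairs of
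polynomials $s_j,t_j\in K[u]$. Then
$$
\gamma(\theta(\phi_r))=\min_\nu v_r\bigl(g_\nu(s,t)\bigr)
-d\sum_{j=0}^n\min\bigl(v_r(s_j),v_r(t_j)\bigr).
$$
As a function of $r$, this is continuous or identically $\infty$. It is at
least $3/D$ for irrational $r$, hence for every $r$.

Take $r$ as in (\ref{cross.lem}). The reduction of $\theta(\phi_r)$ is a
$k(w)$-point of $\PP$ whose $x$-coordinate $\xi$ is admissible. Since
$\gamma>0$, the reductions $t_0s_0\bar e_\nu$ of the $g_\nu$ vanish at this
point. As $\xi\neq 0,\infty$, so do the $\bar e_\nu$. Thus $Z_i$ has a
point over an admissible extension, and $i\in S$ by
(\ref{code.prop}.2).\qed

\section{Proofs of the theorems}

In both cases we map $W$ to a smooth, projective variety whose
$F_r$-points, for irrational $r$, lie over confined points of $\PP$. Then
(\ref{exist.lem}) and (\ref{conv.lem}) give the two implications.
Throughout, $r$ is irrational, $F=F_r$ and $\Gamma=\Z\oplus\Z r$. We use
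repeatedly that an integer lies in $m\Gamma$ iff it is divisible by $m$.

\begin{say}[Proof of (\ref{main.thm})]\label{pf.main} {\ }

Let $U\subset \A^6\times\A^{10}\times\A^{15}\times\A^{n+1}$ be the
hypersurface
$$
N_6(a)+\pi N_{10}(a')+\pi^2N_{15}(a'')=f(y^{2p}/\pi,z).
$$
Its dimension is $n+31$, which does not depend on $i$. Let
$m\in\{6,10,15\}$. The algebra $K_0(\omega_m)\otimes_{K_0}K_0(\omega_m)$
has $K_0(\omega_m)$ as a direct factor. So, after a linear change of
coordinates over $K_0(\omega_m)$, the form $N_m$ is the product of one
coordinate $\ell$ and of a form $N'$ in the other $m-1$ coordinates. The
equation of $U$ becomes $\ell N'=G$, where $G$ is a nonzero polynomial in
the remaining variables. Hence $U$ is geometrically integral, and it is
rational over $K_0(\omega_m)$.

Let $X=X_i$ be a projective resolution of the closure of $U$ in
$\p^{31}\times\PP$ which is an isomorphism over the smooth locus $U^0$ of
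$U$. Such a resolution can be computed \cite{bm}. We identify $W$ with
its image in $U\cap\{a'=a''=0\}$. By Euler's formula $W\subset U^0$. This
gives points $P_i=P$ and $P'_i=P'$ in $X(K_0)$.

Properties (\ref{main.thm}.1) and (\ref{main.thm}.2) are now clear. Let
$L\supset K_0$ be a field. Then $L\otimes_{K_0}K_0(\omega_m)$ is a product
of fields whose degrees over $L$ add up to $m$, and $X$ is rational over
each of them. On a smooth, projective, rational variety every zero cycle of
degree $0$ is rationally equivalent to zero \cite[Prop.\ 6.3]{ctc}. Pulling
back and pushing forward, we see that the kernel of
$\deg:CH_0(X_L)\to\Z$ is killed by $6$, $10$ and $15$. So it is zero. Since
$X$ has a $K_0$-point, (\ref{main.thm}.3) follows.

If $i\in S$, then $P$ and $P'$ are $R$-equivalent on $X_K$ by
(\ref{exist.lem}).

For the converse, consider a point of $U(F)$. By (\ref{norm.say}), each of
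the three terms on the left hand side of the equation is zero or has
valuation in
$$
6\Gamma,\qquad 1+10\Gamma,\qquad 2+15\Gamma,
$$
respectively. These cosets are pairwise disjoint, since $1\notin 2\Gamma$,
$2\notin 3\Gamma$ and $1\notin 5\Gamma$. So the left hand side is zero or
has its valuation in one of them. None of them meets $3+30\Gamma$, since
$3\notin 6\Gamma$, $2\notin 10\Gamma$ and $1\notin 15\Gamma$. By
(\ref{value.lem}) the point $(y,z)$ is therefore confined.

Since $X$ is smooth and $F$ is complete, $U^0(F)$ is dense in $X(F)$ by
the implicit function theorem. Hence the projection $X\to\PP$ sends every
point of $X(F)$ to a confined point. If a chain in $X$ joins $P$ to $P'$,
then its image in $\PP$ satisfies the assumptions of (\ref{conv.lem}), and
so $i\in S$.\qed
\end{say}

\begin{say}[Proof of (\ref{hyp.thm})]\label{pf.hyp} {\ }

We put $W$ into a projective space, combine its equations by means of an
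anisotropic form, and perturb the result to make it smooth. The new
variety no longer maps to $\PP$, so we also need a rational retraction
onto $\PP$.

Set $\mu=dD/6$ and $(m_0,\dots,m_n)=(2p\mu,\mu,\dots,\mu)$. The form
$$
f^*=f(\pi s_0^{2p},t_0^{2p},s_1,t_1,\dots,s_n,t_n)
$$
has multidegree $(6m_0,\dots,6m_n)$. Let $\iota:\PP\to\p^M$ be the
embedding given by all monomials of multidegree $(m_0,\dots,m_n)$, and
write $T$ for the coordinates on $\p^M$. As a scheme over $\Z$, the image
is defined by quadrics $Q_1,\dots,Q_l$. Choose a sextic form $\tilde f(T)$
over $O_0$ which pulls back to $f^*$. Set
$$
c_j=B_{m_j-1}(s_j,t_j)\prod_{j'\neq j}B_{m_{j'}}(s_{j'},t_{j'}).
$$
Then $s_jc_j$ and $t_jc_j$ are pull backs of linear forms in $T$ over
$O_0$. These $n+1$ pairs of linear forms define a rational map
$\rho:\p^M\map\PP$. The $c_j$ are units at normalized $F$-points, so
$\rho\circ\iota$ is defined on $\PP(F)$ and is the identity there.

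Choose $\Delta$ so large that $R:=\Delta^2-l-1$ satisfies $R>M+6$ and
$R\geq 6\Delta$. Let $\Psi=\sum_{j=0}^{\Delta-1}\pi^jN_\Delta(A_j)$, where
the $A_j$ are disjoint blocks of $\Delta$ variables. Over $F$ the nonzero
summands have different valuations modulo $\Delta\Gamma$. Thus, if
$v(\Psi)\geq\Delta(\lambda+1)$ for some $\lambda$, then all the $\Delta^2$
arguments of $\Psi$ have valuation greater than $\lambda$.

Set $\Lambda=6+dD$. In $\p^{M+6+R}$, with coordinates $T$,
$a=(a_1,\dots,a_6)$ and $b=(b_1,\dots,b_R)$, let $X=X_i$ be given by
$$
\Psi\bigl(N_6(a)-\tilde f(T),\,Q_1^3,\dots,Q_l^3,\,b_1^6,\dots,b_R^6\bigr)
+\pi^{\Delta(3\Lambda+1)}\sum_{j=1}^R b_jH_j=0,
$$
where the $H_j$ are forms of degree $6\Delta-1$ over $O_0$.

For general $H_j$ this hypersurface is smooth. Indeed, being singular at a
given point with $b\neq 0$ imposes $M+7+R$ independent affine linear
conditions on the coefficients of the $H_j$. At a point of the
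$(M+6)$-dimensional subspace $b=0$, the derivatives with respect to the
$b_j$ already impose $R>M+6$ independent conditions. So the bad choices
lie in a proper closed subset. Since $O_0$ is infinite, a search finds
$H_j$ for which $X$ is smooth. It is Fano since $6\Delta\leq R$.

The formula $(a,y,z)\mapsto(\iota(y,z):\pi^{\mu}a:0)$, where the monomials
are evaluated with all $s_j=1$, defines a morphism $W\to X$. Let
$P_i,P'_i$ be the images of $P,P'$. If $i\in S$, they are $R$-equivalent
over $K$ by (\ref{exist.lem}).

Next let $(T:a:b)\in X(F)$, with coordinates of minimal valuation $0$. We
claim that $\rho$ is defined at $T$ and that $\rho(T)$ is confined. Let
$O_F$ be the valuation ring of $F$ and $I$ the ideal of elements of
valuation greater than $\Lambda$. Every argument of $\Psi$ has valuation
greater than $3\Lambda$. Hence
$$
N_6(a)\equiv\tilde f(T)\bmod I,\qquad Q_\nu(T)\in I,\qquad v(b_j)>0.
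$$
Some coordinate of $T$ is a unit. Otherwise some $a_j$ would be a unit,
and then $N_6(a)$ would be a unit while $\tilde f(T)$ is not. So $T$
defines a point of $\iota(\PP)$ over the local ring $O_F/I$. This means
that $T\equiv\epsilon\,\iota(\beta)\bmod I$ for a unit $\epsilon$ and a
point $\beta\in\PP(F)$ in normalized coordinates. The $c_j(\beta)$ are
units. Therefore $\rho$ is defined at $T$, and $\rho(T)$ has normalized
coordinates $(s_j,t_j)$ which are congruent to those of $\beta$ modulo $I$.
In these coordinates
$$
N_6(a)\equiv\epsilon^6f^*(\rho(T))\bmod I.
$$
The pair $(\pi s_0^{2p},t_0^{2p})$ has minimal valuation between $0$ and
$1$. If $\rho(T)$ is not confined, (\ref{value.lem}) thus shows that
$v(f^*(\rho(T)))$ lies in $3+30\Gamma$ and is less than $6+dD=\Lambda$. By
the congruence it equals $v(N_6(a))$, which lies in $6\Gamma$. This is
impossible, and the claim follows.

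The claim applies in particular to the points of $X(K)\subset X(F)$. So
$(T:a:b)\mapsto\rho(T)$ is defined at the generic point and at the end
points of every member of a chain in $X$. It transforms a chain from $P_i$
to $P'_i$ into a chain in $\PP$ as in (\ref{conv.lem}). Hence $i\in S$ if
such a chain exists.\qed
\end{say}

\begin{exmp}
The confinement used above can be seen in a small example. Let $K=\Q_3$
and let $E\subset\p^2$ be the cubic $g=z^2+z-x^3+x=0$. Its reduction
$\bar E$ is smooth and has 7 points over $\F_3$. Consider the conic bundle
$$
a_1^2+a_2^2=3g(x,z)^2+9.
$$
Let $X$ be a smooth, projective model which contains its smooth locus and
maps to $\p^2$. The points $(3,0,x,z)$ give a section over $E$.

Let $r$ be irrational. The left hand side is zero or has valuation in
$2\Gamma$. If the cubic form of $E$ has valuation less than $1/2$ at a
point of $\p^2(F_r)$ with primitive coordinates, then the right hand side
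has valuation in $1+2\Gamma$ there. As in (\ref{pf.main}), we conclude that
the cubic form has valuation at least $1/2$ on the image of $X(F_r)$.

Let $\phi:\p^1\to X$ be a $K$-morphism. By continuity, the image of
$\phi_r$ in $\p^2$ reduces to a point of $\bar E$ for every real $r$. This
is an $\F_3$-point since $\bar E$ is not a rational curve. It is locally
constant in $r$, hence constant. Letting $r\to\pm\infty$ shows that
$\phi(0)$ and $\phi(\infty)$ have the same reduction in $\bar E$. We obtain
a surjection $X(K)/R\to\bar E(\F_3)$, so $X(K)$ has at least 7 classes.

Here the scheme to which chains are confined has no rational curves, and
so the classes are easily told apart. In the theorems, its rational curves
encode the set $S$.
\end{exmp}

\end{document}
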